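\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\def\KE{{\rm KE}}
\def\ac{{\rm ac}}

\title{A continuity method to compute minimal volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Since Gromov's work \cite{gromov}, it has been a basic question how small the volume of a manifold can be under a curvature bound. For scalar curvature on a complex surface of general type, LeBrun \cite{lebrun} found that the answer is given by the volume of the canonical bundle. Chen, Xiong and Zhang \cite{cxz} recently conjectured the corresponding statement for Hermitian metrics on compact complex manifolds of any dimension. In this paper we prove their conjecture, in a stronger form which bounds the Ricci form from below. The same argument solves Demailly's problem of expressing the volume of a line bundle by Morse integrals, on every compact complex manifold. Our tool is the continuity method of La Nave and Tian \cite{lt}.

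Let $M$ be a compact connected complex manifold of dimension $n\ge 2$ with a Hermitian metric $\omega_0$. We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. The Chern--Ricci form and the Chern scalar curvature of a Hermitian metric $\omega$, and the volume of a holomorphic line bundle $L$, are
$$\Ric(\omega)=-dd^c\log\omega^n,\qquad S(\omega)=\tr_\omega\Ric(\omega),\qquad
\vol(L)=\limsup_{k\to\infty}\frac{n!}{k^n}\,h^0(M,L^k).$$

La Nave and Tian replaced the K\"ahler--Ricci flow by the equations $\omega=\omega_0-t\Ric(\omega)$, whose solutions automatically satisfy $\Ric(\omega)\ge -t^{-1}\omega$. The Hermitian version is due to Sherman and Weinkove \cite{sw}. Unless $K_M$ is nef, this path stops at a finite time, and the program in \cite{lt} continues it by performing a surgery on $M$. Since we must stay on $M$, we change the equation instead. For $0<\epsilon<1/n$, consider
\begin{equation}\label{eq:main}
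\omega\,=\,\omega_0\,-\,t\Ric(\omega)\,+\,\epsilon\,(\tr_{\omega_0}\omega)\,\omega_0 .
\end{equation}
The new term is positive, so the lower bound on the Ricci form is kept. It also makes the equation uniformly elliptic, and then the path can end only by losing all of its volume:

\begin{theo}\label{th:1}
For any $\omega_0$ and $\epsilon\in(0,1/n)$, there is a $T\in(0,\infty]$ such that \eqref{eq:main} has a unique Hermitian solution $\omega_t$ for each $t\in(0,T)$. If $T<\infty$, then $\omega_t^n\to0$ uniformly as $t\to T$. If $K_M$ is pseudo-effective, then $T=\infty$.
\end{theo}

We use these metrics to compute the following invariants. All infima are over Hermitian metrics, and $S_-=\max(-S,0)$.
\begin{align*}
V_{\Ric}(M)&=\inf\Big\{\int_M\omega^n\ \Big|\ \Ric(\omega)\ge-\omega\Big\},&
I_-(M)&=\inf\ n^{-n}\!\int_M S_-(\omega)^n\,\omega^n,\\
V_{S}(M)&=\inf\Big\{\int_M\omega^n\ \Big|\ S(\omega)\ge-n\Big\},&
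I(M)&=\inf\ n^{-n}\!\int_M |S(\omega)|^n\,\omega^n .
\end{align*}
Up to normalization, $V_S$, $I_-$ and $I$ are the invariants studied in \cite{cxz}. It is shown there that they are at least $\vol(K_M)$, with equality if $M$ is K\"ahler and $K_M$ is nef. The conjecture in \cite{cxz} is that equality holds for any compact complex manifold, at least when $K_M$ is big. Our main result is:

\begin{theo}\label{th:2}
For every compact complex manifold $M$,
$$V_{\Ric}(M)\,=\,V_S(M)\,=\,I_-(M)\,=\,\vol(K_M),\qquad I(M)\,=\,\vol(K_M)+\vol(K_M^{-1}).$$
\end{theo}

Thus the conjecture is always true for $V_S$ and $I_-$. For $I$, it is true exactly when $K_M^{-1}$ is not big, which includes all manifolds of general type. The statement on $V_{\Ric}$ would be false if only K\"ahler metrics were allowed (see Section 5).

The method applies to any line bundle. For a real $(1,1)$-form $\theta$, let $M(\theta,q)$ be the set where $\theta$ has $q$ negative and $n-q$ positive eigenvalues, and put $m_q(\theta)=\int_{M(\theta,q)}(-1)^q\theta^n$. Demailly's Morse inequalities \cite{dem85} state that
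\begin{equation}\label{eq:morse}
\hat h^q(L)\,:=\,\limsup_{k\to\infty}\frac{n!}{k^n}\,h^q(M,L^k)\,\le\,m_q(\theta)
\end{equation}
for the Chern form $\theta$ of any smooth Hermitian metric on $L$. In \cite{dem10,dem11} he asked whether $\hat h^q(L)$ is the infimum of the right side. He proved this on projective manifolds when $q=0$ or $n=2$, using the orthogonality estimate of \cite{bdpp}. We remove projectivity from both results.

\begin{theo}\label{th:3}
Let $L$ be a holomorphic line bundle on a compact complex manifold $M$. There are smooth Hermitian metrics on $L$ whose Chern forms $\theta_j$ satisfy
$$m_0(\theta_j)\to\hat h^0(L)=\vol(L),\qquad m_n(\theta_j)\to\hat h^n(L)=\vol(L^{-1}).$$
If $n=2$, then also $m_1(\theta_j)\to\hat h^1(L)$.
\end{theo}

When $L$ is not pseudo-effective, the statement for $m_0$ is known from the work of Yang \cite{yang1,yang2}. So is the vanishing of $V_S$ and $I_-$ when $K_M$ is not pseudo-effective.

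Finally, we describe the metrics of almost minimal volume. If $M$ is projective and of general type, we denote by $\omega_\KE$ its singular K\"ahler--Einstein metric.

\begin{theo}\label{th:4}
Let $M$ be projective and of general type. Every Hermitian metric with $S(\omega)\ge-n$ satisfies $\omega^n\ge\omega_\KE^n$. If $S(\omega_j)\ge -n$ and $\int_M\omega_j^n\to\vol(K_M)$, then $\omega_j^n\to\omega_\KE^n$ in $L^1$, and the metrics $\omega_j$ converge to $\omega_\KE$ in measure.
\end{theo}

Adding a multiple of the trace to gain ellipticity is a familiar device in conformal geometry (cf. \cite{gv}), and writing the complex Monge--Amp\`ere equation as a Bellman equation goes back to Gaveau \cite{gaveau}. Combined with the equation of La Nave and Tian, they give smooth metrics which converge weakly to a positive current, unless their volumes tend to zero. We estimate the mass of this current by a theorem of Popovici \cite{popovici}.

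We prove Theorem \ref{th:1} in Section 2. In Section 3, we let $t\to\infty$ and $\epsilon\to0$ and prove Theorems \ref{th:2} and \ref{th:3}. Theorem \ref{th:4} is proved in Section 4. The last section contains some consequences and remaining questions.

\section{Extinction time}

We begin by writing \eqref{eq:main} in terms of a function. In this section, traces and determinants are taken with respect to $\omega_0$ unless another metric is indicated. For $\tau>0$ and a real $(1,1)$-form $A$, set
$$P_\tau(A)\,=\,A+\tau\,(\tr A)\,\omega_0 .$$
Note that $\tr P_\tau(A)=(1+n\tau)\tr A$. Hence $P_\tau(A)>0$ implies $\tr A>0$ and $P_\tau(A)\ge A$. Given a smooth real $(1,1)$-form $\chi$, we look for a smooth function $u$ with
\begin{equation}\label{eq:scalar}
P_\tau(\chi+dd^cu)^n\,=\,e^u\,\omega_0^n,\qquad P_\tau(\chi+dd^cu)>0 .
\end{equation}
Put $s=1/t$, $\tau=\epsilon/(1-n\epsilon)$ and $\theta=-\Ric(\omega_0)$. If $u$ is defined by $(s\omega)^n=e^u\omega_0^n$, then $\Ric(\omega)=-\theta-dd^cu$. Since $P_\tau$ is the inverse of $A\mapsto A-\epsilon(\tr A)\omega_0$, equation \eqref{eq:main} says that $s\omega=P_\tau(\theta+s\omega_0+dd^cu)$. So it is equivalent to \eqref{eq:scalar} with $\chi=\theta+s\omega_0$.

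\begin{lemm}\label{lemm:comp}
Let $u$ and $u'$ solve \eqref{eq:scalar} for $(\chi,\tau)$ and $(\chi',\tau')$. If $\chi\le\chi'$ and $\tau\le\tau'$, then $u\le u'$. In particular, solutions are unique.
\end{lemm}
\begin{proof}
Put $A=\chi+dd^cu$ and $A'=\chi'+dd^cu'$. At a maximum point of $u-u'$ we have $A\le A'$. As $\tr A>0$, it follows that $0<P_\tau(A)\le P_{\tau'}(A')$ there. Taking determinants gives $u\le u'$ at this point.
\end{proof}

The next estimate requires no positivity of $\chi$. This is where the additional term is used.

\begin{lemm}\label{lemm:est}
There are $\gamma\in(0,1)$ and $C$, depending only on $(M,\omega_0)$, $\tau$ and a bound for $\|\chi\|_{C^1}$, such that every solution of \eqref{eq:scalar} satisfies
$$\sup_M u\le C,\qquad \|u-\sup_M u\|_{C^{2,\gamma}}\le C .$$
\end{lemm}
\begin{proof}
At a maximum point of $u$ we have $0<P_\tau(\chi+dd^cu)\le P_\tau(\chi)\le C\omega_0$, which gives the first bound.

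Cover $M$ by finitely many coordinate balls. On a larger concentric ball around each, choose a smooth $\omega_0$-unitary frame and regard $(1,1)$-forms as Hermitian matrices. Let $\mathcal B$ be the set of Hermitian matrices $B\ge0$ with $\tr B=1$. If $G>0$, the arithmetic-geometric mean inequality gives
\begin{equation}\label{eq:amgm}
\tr(BG)\,\ge\,n\,(\det B)^{1/n}(\det G)^{1/n},
\end{equation}
with equality when $B$ is proportional to $G^{-1}$. For $B\in\mathcal B$ we have $\tr(BP_\tau(A))=\tr((B+\tau\,{\rm Id})A)$. Therefore $u$ solves
\begin{equation}\label{eq:bellman}
\min_{B\in\mathcal B}\Big\{\tr\big((B+\tau\,{\rm Id})(\chi+dd^cu)\big)-n(\det B)^{1/n}e^{u/n}\Big\}\,=\,0 .
\end{equation}
The eigenvalues of $B+\tau\,{\rm Id}$ lie in $[\tau,1+\tau]$. So the real second order operators in \eqref{eq:bellman} are uniformly elliptic, independently of $B$ and $u$.

Choosing the minimizing $B$ at each point, we see that $w=\sup_Mu-u\ge0$ solves a uniformly elliptic linear equation whose right side is bounded by $C$. The Krylov--Safonov Harnack inequality \cite[Chapter 4]{cc} gives $\sup w\le C(\inf w+1)$ on each ball of the cover. Since $w$ vanishes somewhere and $M$ is connected, $w\le C$ on $M$. The accompanying H\"older estimate then bounds $w$ in $C^\gamma$ for some $\gamma>0$. As $u\le C$, it also bounds $e^{u/n}$ in $C^\gamma$.

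Now treat $e^{u/n}$ as a given function. Then \eqref{eq:bellman} has the form $\min_B(L_B(-w)-f_B)=0$, where the $L_B$ are uniformly elliptic, and their coefficients and the $f_B$ are uniformly bounded in $C^\gamma$. For such Bellman equations, after decreasing $\gamma$, the interior $C^{2,\gamma}$-norm of a solution is controlled by its $C^0$-norm and these bounds. This is the Evans--Krylov estimate for H\"older coefficients (\cite{safonov}, \cite[Chapter 8]{cc}), and it finishes the proof.
\end{proof}

Fix $\tau$, and let $\mathcal E$ be the set of smooth $\chi$ for which \eqref{eq:scalar} has a solution.

\begin{lemm}\label{lemm:open}
The set $\mathcal E$ is open and contains all positive forms. If $\chi_j\in\mathcal E$ converge smoothly to $\chi$ and the solutions $u_j$ satisfy $\sup_Mu_j\ge-C$, then $\chi\in\mathcal E$.
\end{lemm}
\begin{proof}
Let $u$ be a solution and $\omega=P_\tau(\chi+dd^cu)$. The linearization of the logarithm of \eqref{eq:scalar} is
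$$v\,\mapsto\,\tr_\omega dd^cv+\tau\,(\tr_\omega\omega_0)\tr dd^cv-v .$$
It is elliptic with negative zeroth order coefficient, so it is an isomorphism from $C^{2,\gamma}$ to $C^\gamma$. The Implicit Function Theorem gives $C^{2,\gamma}$-solutions for nearby $\chi$, and these are smooth by the Schauder theory. Thus $\mathcal E$ is open.

In the last assertion, Lemma \ref{lemm:est} shows that a subsequence of $u_j$ converges in $C^2$ to some $u\in C^{2,\gamma}$. The form $P_\tau(\chi+dd^cu)$ is semi-positive with determinant $e^u$, hence positive. So $u$ is a solution, and again it is smooth.

Finally, let $\chi>0$ and put $\chi_\lambda=(1-\lambda)(1+n\tau)^{-1}\omega_0+\lambda\chi$ for $\lambda\in[0,1]$. For $\lambda=0$, the function $0$ is a solution. At a minimum point of a solution for $\chi_\lambda$, we have $e^u\omega_0^n\ge\chi_\lambda^n\ge c\,\omega_0^n$ with $c>0$ independent of $\lambda$. So $\{\lambda\,|\,\chi_\lambda\in\mathcal E\}$ is open and closed, and $\chi\in\mathcal E$.
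\end{proof}

From now on, $\theta$ is any smooth closed real $(1,1)$-form. We call it pseudo-effective if $\theta+dd^c\psi\ge0$ for some quasi-plurisubharmonic function $\psi$. We denote by $u_{s,\tau}$ the solution of \eqref{eq:scalar} with $\chi=\theta+s\omega_0$.

\begin{prop}\label{prop:ext}
For each $\tau>0$ there is an $s_*(\tau)\in[0,\infty)$ such that $u_{s,\tau}$ exists for all $s>s_*(\tau)$. If $s_*(\tau)>0$, then $\sup_Mu_{s,\tau}\to-\infty$ as $s$ decreases to $s_*(\tau)$. If $\theta$ is pseudo-effective, then $s_*(\tau)=0$.
\end{prop}
\begin{proof}
By Lemma \ref{lemm:open}, $u_{s,\tau}$ exists for all large $s$. Let $s_*\ge0$ be the smallest number such that it exists for all $s>s_*$. Suppose $s_*>0$. If $\sup_Mu_{s,\tau}$ stayed bounded below along a sequence decreasing to $s_*$, Lemma \ref{lemm:open} would give solutions for all $s$ near $s_*$. This contradicts the choice of $s_*$.

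Now assume $\theta+dd^c\psi\ge0$. Let $x$ be a maximum point of the upper semi-continuous function $\psi-u_{s,\tau}$, and write $\theta=dd^c\rho$ near $x$. Up to a constant, the smooth function $\rho+u_{s,\tau}$ touches the plurisubharmonic function $\rho+\psi$ from above at $x$. Hence $\theta+dd^cu_{s,\tau}\ge0$ at $x$, and \eqref{eq:scalar} gives $u_{s,\tau}(x)\ge n\log s$. So $s_*$ cannot be positive.
\end{proof}

Taking $\theta=-\Ric(\omega_0)$ and $T=1/s_*(\tau)$, we obtain Theorem \ref{th:1}.

\section{Proof of Theorems \ref{th:2} and \ref{th:3}}

The coefficients of a positive $(1,1)$-current $R$ are measures. We denote by $R_\ac$ its absolutely continuous part, and by $R_\ac^n$ the pointwise $n$-th power of this part. We will use the following theorem of Popovici \cite{popovici}, which was proved by Boucksom \cite{boucksom} in the K\"ahler case.

\begin{lemm}\label{lemm:pop}
Let $L$ be a holomorphic line bundle on a compact complex manifold $M$. If the Chern current $R$ of a singular Hermitian metric on $L$ is positive, then $\int_MR_\ac^n\le\vol(L)$.
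\end{lemm}

Let $\theta$ be the Chern form of a smooth metric on $L$. The Chern forms of all smooth metrics on $L$ are then the forms $\theta+dd^cu$ with $u$ smooth. Both theorems follow from the next proposition.

\begin{prop}\label{prop:key}
There are smooth functions $u_j$ and Hermitian metrics $\omega_j$ such that, with $\theta_j=\theta+dd^cu_j$,
\begin{equation}\label{eq:key}
\omega_j\ge\theta_j,\qquad \omega_j^n=e^{u_j}\omega_0^n,\qquad \lim_{j\to\infty}\int_M\omega_j^n=\lim_{j\to\infty}m_0(\theta_j)=\vol(L).
\end{equation}
If $L$ is pseudo-effective, we can also arrange that $\tr_{\omega_0}\theta_j>-n/j$.
\end{prop}
\begin{proof}
We will take $u_j=u_{s_j,\tau_j}$ and $\omega_j=P_{\tau_j}(\theta_j+s_j\omega_0)$ for suitable $s_j,\tau_j>0$. The first two properties then hold by construction. On $M(\theta_j,0)$ we have $0<\theta_j\le\omega_j$, so \eqref{eq:morse} gives
$$\vol(L)\,\le\, m_0(\theta_j)\,\le\,\int_M\omega_j^n .$$
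It remains to achieve $\limsup\int_M\omega_j^n\le\vol(L)$.

If $s_*(\tau)>0$ for some $\tau$, we fix this $\tau$ and let $s_j$ decrease to $s_*(\tau)$. The volumes tend to $0$ by Proposition \ref{prop:ext}. This case does not occur if $L$ is pseudo-effective.

Otherwise, we take $s_j=\tau_j=1/j$. The trace of $\theta_j+s_j\omega_0$ is positive, which is the last assertion of the proposition. By Lemma \ref{lemm:comp}, the sequence $u_j$ is decreasing. If $\sup_Mu_j\to-\infty$, the volumes again tend to $0$. So assume that $\sup_Mu_j$ is bounded. Since $\tr_{\omega_0}dd^cu_j\ge-C$, Green's formula for the fixed operator $\tr_{\omega_0}dd^c$ (cf. \cite[Appendix]{as}) bounds $u_j$ in $L^1$. Hence $u_j$ decreases to some $u\in L^1(M)$, and $u_j$, $e^{u_j/n}$ and $e^{u_j}$ all converge in $L^1$.

Put $R=\theta+dd^cu$. In the sense of distributions, $\theta_j+s_j\omega_0$ converges to $R$, and its trace converges to $\tr_{\omega_0}R$. Since $\tau_j\to0$, it follows that $\omega_j\to R$. In particular, $R\ge0$.

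\vskip 0.1in
\noindent
{\bf Claim}: $R_\ac^n\ge e^u\omega_0^n$ almost everywhere.
\vskip 0.1in

To see this, we work in a holomorphic chart and identify forms with their coefficient matrices. For a constant positive definite matrix $B$ with $\det B=1$, \eqref{eq:amgm} gives
$$\tr(B\omega_j)\,\ge\,n\,(e^{u_j}\det\omega_0)^{1/n}.$$
Letting $j\to\infty$, we get $\tr(BR)\ge n(e^u\det\omega_0)^{1/n}$ as measures. The right side is absolutely continuous, so the inequality holds almost everywhere with $R_\ac$ in place of $R$. Outside one null set, it holds for all $B$ in a countable dense set, and hence for all $B$. For a semi-positive matrix $G$, the infimum of $\tr(BG)$ over such $B$ is $n(\det G)^{1/n}$. The claim follows.

By the claim and Lemma \ref{lemm:pop},
$$\lim_{j\to\infty}\int_M\omega_j^n\,=\,\int_Me^u\omega_0^n\,\le\,\int_MR_\ac^n\,\le\,\vol(L).$$
This proves the proposition.
\end{proof}

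\begin{proof}[Proof of Theorem \ref{th:3}]
We first find $\theta_j$ with $m_0(\theta_j)\to\vol(L)$ and $m_n(\theta_j)\to\vol(L^{-1})$. Note that $m_n(\theta)=m_0(-\theta)\ge\vol(L^{-1})$ for every Chern form $\theta$ of $L$.

If $L$ is pseudo-effective, take $\theta_j$ from Proposition \ref{prop:key}. On $M(\theta_j,n)$, the form $-\theta_j$ is positive with trace less than $n/j$. So $m_n(\theta_j)\le j^{-n}\int_M\omega_0^n\to0$, and in particular $\vol(L^{-1})=0$. If $L^{-1}$ is pseudo-effective, apply the same argument to $L^{-1}$.

If neither is pseudo-effective, we argue as in \cite{yang1}. Recall that a Hermitian metric $g$ is Gauduchon if $dd^cg^{n-1}=0$. By Lamari's criterion \cite{lamari}, $\theta$ is pseudo-effective if and only if $\int_M\theta\wedge g^{n-1}\ge0$ for all such $g$. So this integral takes both signs. The forms $g^{n-1}$ form a convex set, because every positive $(n-1,n-1)$-form is the $(n-1)$-st power of a Hermitian metric \cite{michelsohn}. Hence the integral vanishes for some Gauduchon metric $g$, and then $\tr_g(\theta+dd^cu)=0$ has a smooth solution \cite{gauduchon}. The form $\theta+dd^cu$ is nowhere definite, so its $m_0$ and $m_n$ vanish, and so do both volumes.

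Next we check that $\hat h^n(L)=\vol(L^{-1})$. By \eqref{eq:morse} and the above, $\hat h^n(L)\le\vol(L^{-1})$. If $\vol(L^{-1})>0$, then $M$ is Moishezon. Kodaira's lemma on a projective modification shows that $K_M\otimes L^{-k_0}$ has a non-zero section for some $k_0$. By Serre duality, $h^n(M,L^k)\ge h^0(M,L^{k_0-k})$, which gives the opposite inequality.

Finally let $n=2$. Then $m_1(\theta_j)=m_0(\theta_j)+m_2(\theta_j)-L^2$. In each of the cases above, at least one of $\hat h^0(L)$ and $\hat h^2(L)$ is zero. So the Riemann--Roch formula gives $\hat h^1(L)=\hat h^0(L)+\hat h^2(L)-L^2$, which is the limit of $m_1(\theta_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
For a Hermitian metric $\omega$, the form $\Theta=-\Ric(\omega)$ is a Chern form of $K_M$. Wherever $\Theta$ is definite, \eqref{eq:amgm} gives
\begin{equation}\label{eq:point}
|\Theta^n|\,\le\,n^{-n}\,|S(\omega)|^n\,\omega^n .
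\end{equation}
Moreover $S(\omega)<0$ on $M(\Theta,0)$. By \eqref{eq:morse}, we obtain
$$\vol(K_M)\le I_-(M)\le V_S(M)\le V_{\Ric}(M),\qquad \vol(K_M)+\vol(K_M^{-1})\le I(M).$$
Now apply Proposition \ref{prop:key} to $L=K_M$ and $\theta=-\Ric(\omega_0)$. By \eqref{eq:key},
$$\Ric(\omega_j)\,=\,\Ric(\omega_0)-dd^cu_j\,=\,-\theta_j\,\ge\,-\omega_j,\qquad\int_M\omega_j^n\to\vol(K_M).$$
Hence $V_{\Ric}(M)\le\vol(K_M)$, and the first statement follows.

For the second, by Theorem \ref{th:3} it is enough to show that $I(M)\le m_0(\Theta)+m_n(\Theta)$ for every $\Theta=\theta+dd^cu$. Let $a=|\Theta^n/\omega_0^n|^{1/n}$ where $\Theta$ is definite, and $a=0$ elsewhere. This function is continuous. Fix $\delta>0$ and consider positive Hermitian forms $B$ on the cotangent spaces such that, in an $\omega_0$-unitary frame,
\begin{equation}\label{eq:B}
|\tr(B\Theta)|\,<\,n\,(a+\delta)\,(\det B)^{1/n}.
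\end{equation}
Such a $B$ exists at each point. If $\Theta$ is definite, take $B=\pm\Theta^{-1}$. If it has eigenvalues of both signs, choose $B$ with $\tr(B\Theta)=0$. If it has a kernel, take $B$ very large in the direction of the kernel.

Condition \eqref{eq:B} is open, and it is convex in $B$ because $\det^{1/n}$ is concave. So a partition of unity gives a smooth $B$ satisfying it on all of $M$. The condition is also homogeneous, so we may multiply $B$ by a positive function and assume that the dual metric $\omega$ has $\omega^n=e^u\omega_0^n$. Then $\Ric(\omega)=-\Theta$, and \eqref{eq:B} reads
$$n^{-n}\,|S(\omega)|^n\,\omega^n\,<\,(a+\delta)^n\,\omega_0^n .$$
Integrating and letting $\delta\to0$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{th:4}}

Let $M$ be projective and of general type, and put $\theta=-\Ric(\omega_0)$. We recall two known results.

First, by \cite{bchm,egz,begz}, $\omega_\KE=\theta+dd^c\varphi$ is a positive current on $M$ which is a smooth K\"ahler metric on a dense Zariski open set $U$. On $U$, the volume form $\mu=\omega_\KE^n$ equals $e^\varphi\omega_0^n$, and its total mass is $\vol(K_M)$.

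Second, let $\Theta$ be a smooth Chern form of $K_M$, and let $w$ be the largest non-positive $\Theta$-plurisubharmonic function. Berman \cite{berman} proved that $w$ is locally $C^{1,1}$ on the ample locus of $K_M$, which we may assume contains $U$. Moreover, with $R=\Theta+dd^cw$ and $D=\{w=0\}$, we have almost everywhere on $U$
\begin{equation}\label{eq:berman}
R=\Theta\ \text{ on }D,\qquad R^n=0\ \text{ outside }D,\qquad\text{and}\quad\int_UR^n=\vol(K_M).
\end{equation}

Now let $S(\omega)\ge-n$, and put $f=\log(e^\varphi\omega_0^n/\omega^n)$. This function is quasi-plurisubharmonic, and $dd^cf=\omega_\KE+\Ric(\omega)$. Write $\Delta=\tr_\omega dd^c$. Dropping the singular part of $\omega_\KE$ and using \eqref{eq:amgm}, we get
$$\Delta f\,\ge\,n\,e^{f/n}-n\,\ge\,f$$
as distributions on $M$. By the Maximum Principle, the inverse of $1-\Delta$ preserves non-negativity of smooth functions, and so, by approximation, of measures. Hence $f\le0$, that is, $\omega^n\ge\mu$.

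Next let $\omega_j$ be as in the theorem, and let $f_j$ be the corresponding functions. Since $\omega_j^n\ge\mu$ and the total masses converge, $\omega_j^n\to\mu$ in $L^1$. As $0\le-f_j\le e^{-f_j}-1$, we also have $f_j\to0$ in $L^1(\mu)$.

Define $w_j$, $R_j$ and $D_j$ as above from $\Theta_j=-\Ric(\omega_j)$. The function $f_j$ is non-positive and $\Theta_j$-plurisubharmonic, so $f_j\le w_j\le0$. Therefore
\begin{equation}\label{eq:weak}
R_j\,=\,\omega_\KE+dd^c(w_j-f_j)\,\to\,\omega_\KE\quad\text{weakly on }U.
\end{equation}
Almost everywhere on $D_j$ we have $R_j\ge0$ and $\tr_{\omega_j}R_j=-S(\omega_j)\le n$. So \eqref{eq:berman} gives $R_j^n\le\omega_j^n$ on $U$. The masses of the two sides have the same limit. Hence $R_j^n/\mu\to1$ in $L^1(\mu)$, and in particular $\mu(U\setminus D_j)\to0$.

We now use twice the following elementary fact: if $n$ non-negative numbers have sum at most $n+o(1)$ and product $1+o(1)$, then each of them is $1+o(1)$. Applied on $D_j$, it shows that the eigenvalues of $R_j$ with respect to $\omega_j$ tend to $1$ in measure. On the other hand, the functions
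$$\tr_{\omega_\KE}R_j-n\,(R_j^n/\mu)^{1/n}$$
are non-negative, and they tend weakly to $0$ on $U$ by \eqref{eq:weak}. So they tend to $0$ in $L^1_{\rm loc}(U)$. Thus the eigenvalues of $R_j$ with respect to $\omega_\KE$ also tend to $1$ in measure. Combining the two statements, we get $\omega_j\to\omega_\KE$ in measure, as required.

\section{Minimal volumes revisited}

Theorem \ref{th:2} turns facts from birational geometry into statements about Hermitian metrics. In particular, it gives the gap for the minimal volume predicted in \cite{cxz}.

\begin{coro}
The invariant $V=V_{\Ric}=V_S=I_-$ has the following properties.

\vskip 0.05in
\noindent
(1) It is a bimeromorphic invariant, and it is positive exactly for manifolds of general type.

\vskip 0.05in
\noindent
(2) There is a $c_n>0$ such that $V(M)<c_n$ implies $V(M)=0$. Moreover, the values of $V$ in dimension $n$ contain no infinite strictly decreasing sequence.

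\vskip 0.05in
\noindent
(3) The infimum defining $V_S$ is attained if and only if $K_M$ is ample, and then only by the K\"ahler--Einstein metric.
\end{coro}
\begin{proof}
Plurigenera are bimeromorphic invariants, which gives (1). A manifold of general type is bimeromorphic to a projective one. So (2) follows from the lower bound \cite{hm,takayama,tsuji} and the descending chain condition \cite{hmx} for canonical volumes of smooth projective $n$-folds of general type.

For (3), let $\omega$ be a minimizer and $\Theta=-\Ric(\omega)$. By \eqref{eq:morse} and \eqref{eq:point},
$$\vol(K_M)\,\le\, m_0(\Theta)\,\le\,\int_M\omega^n\,=\,\vol(K_M).$$
So $M(\Theta,0)$ has full measure, and $\Theta=\omega$ there. Hence $\Ric(\omega)=-\omega$ on $M$, so $\omega$ is K\"ahler--Einstein and $K_M$ is ample. The converse follows from the Aubin--Yau theorem.
\end{proof}

The solutions of \eqref{eq:main} are in general not K\"ahler, and this cannot be avoided. Let $\pi:M\to N$ be the blow-up of one point on a projective surface with $K_N$ nef, and let $E$ be the exceptional curve. If $\omega$ is K\"ahler and $\Ric(\omega)\ge-\omega$, then $\beta=[\omega]-c_1(K_M)$ is nef and $\beta\cdot E=[\omega]\cdot E+1>1$. Therefore
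$$\int_M\omega^2\,=\,K_N^2-1+2\,\beta\cdot(\pi^*K_N+E)+\beta^2\,>\,\vol(K_M)+1 .$$

We close with two questions which we do not settle. The first is Demailly's problem for $0<q<n$ in dimension $n\ge3$. Our estimates rest on the concavity of $\det^{1/n}$ on positive matrices, and we know no substitute for it in the intermediate signatures.

The second concerns convergence. Theorem \ref{th:4} applies to all minimizing sequences, and we expect more for the one given by the continuity method.

\begin{conj}
Let $M$ be projective and of general type, and let $\omega_{t,\epsilon}$ solve \eqref{eq:main}. As $t\to\infty$ and $\epsilon\to0$, the metrics $t^{-1}\omega_{t,\epsilon}$ converge smoothly to $\omega_\KE$ on compact subsets of the ample locus of $K_M$.
\end{conj}

The constants in Lemma \ref{lemm:est} degenerate as $\epsilon\to0$, so this requires a new local second order estimate.

\end{document}
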